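\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Td}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\embed}{\hookrightarrow}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The Stefan problem with surface tension and noise]{Well-posedness by noise for the Stefan problem\\ with surface tension}
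\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Melting and freezing under surface tension and a random heat source may be modeled by
\[
d(u+\chi)-\Delta u\,dt=\eps\,(I-\Delta)^{(1-r)/2}\,dW,
\]
where the phase $\chi\in\{0,1\}$ minimizes the sum of interfacial and thermal energy at given enthalpy $u+\chi$. For $\eps=0$ global solutions are not unique. We prove that on the two-dimensional torus the problem is globally well posed for all $\eps>0$ and $0<r<1/2$. Every square-integrable initial enthalpy gives rise to a pathwise unique strong solution, which depends continuously on the datum. No symmetry or smallness is required, and topological changes and jumps of the phase are allowed. The solution is the limit of the whole family of implicit time discretizations, each step of which satisfies the Gibbs-Thomson law.

These facts follow from an abstract theorem for equations whose drift contains the subdifferential of a convex function with the destabilizing sign. This drift is discontinuous and need not lie in the range of the noise. The proof rests on an operator-norm bound for time integrals of the Hessian of the convex function. Crystalline and multiphase energies are covered as well.
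\end{abstract}

\maketitle

\section{Introduction}

Surface tension governs the shape of solidification fronts, from the nucleation of crystals to the growth of dendrites. It enters the two-phase Stefan problem through the \emph{Gibbs-Thomson law}, by which the temperature on the interface is proportional to the curvature. In the course of the evolution components merge, split, and disappear, and whole regions may change phase at once. The model does not say how to continue past such events, and the lack of a global well-posedness theory is a long-standing problem, see \cite{Visintin} and the introduction of \cite{GNS}.

We show that in the plane an additive noise of arbitrarily small amplitude removes this indeterminacy. On the torus $\Td^2=\R^2/\mathbb{Z}^2$ we consider
\begin{gather}
d(u+\chi)-\Delta u\,dt=\eps\,(I-\Delta)^{(1-r)/2}\,dW,\label{eq:heat}\\
\gamma\Per(\chi)-\ip{u}{\chi}\le \gamma\Per(\tilde\chi)-\ip{u}{\tilde\chi}+\tfrac12\norm{\tilde\chi-\chi}_{L^2}^2
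\qquad\forall\,\tilde\chi\in BV(\Td^2;\{0,1\}).\label{eq:min}
\end{gather}
Here $u$ is the \emph{temperature}, $\chi\in BV(\Td^2;\{0,1\})$ is the indicator of the \emph{liquid phase}, $\Per$ is the perimeter, $\gamma>0$ is the \emph{surface tension}, and $W$ is a cylindrical Wiener process on $L^2(\Td^2)$. Relation \eqref{eq:heat} is the balance of the \emph{enthalpy} $e=u+\chi$. Relation \eqref{eq:min} says formally that $\chi$ minimizes $\gamma\Per(\chi)+\frac12\int u^2$ at given $e$. It is the stability condition of the variational approach to the Stefan-Gibbs-Thomson problem, see \cite{Luckhaus,Visintin} and, for this form, {\sc Rossi \& Savar\'e} \cite{RS}.

We treat \eqref{eq:heat}--\eqref{eq:min} as an instance of the abstract problem
\begin{equation}\label{eq:0}
de+A(e-\chi)\,dt=G\,dW,\qquad
\chi\in\cM(e):=\operatorname{argmin}\big(\psi-\ip{e}{\cdot}\big),\qquad e(0)=e_0,
\end{equation}
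where $A$ is linear, self-adjoint, and nonnegative, and the energy $\psi$ need not be convex. The elements of $\cM(e)$ are subgradients of the convex conjugate $\psi^*$. They occur in \eqref{eq:0} with the sign opposite to that required by the theory of monotone operators.

For $\eps=0$, global weak solutions were found by {\sc Luckhaus} \cite{Luckhaus}, who also observed that they are not unique. Other constructions are due to {\sc Almgren \& Wang} \cite{AW}, {\sc R\"oger} \cite{Roeger}, and {\sc Rossi \& Savar\'e} \cite{RS}. Classical solutions are unique, but are available for short times, see {\sc Escher, Pr\"uss, \& Simonett} \cite{EPS}, or near equilibria, see {\sc Had\v zi\'c \& Guo} \cite{HG}. Under radial symmetry, {\sc Nadtochiy \& Shkolnikov} \cite{NS} and {\sc Guo, Nadtochiy, \& Shkolnikov} \cite{GNS} proved global existence and uniqueness in a class of physical solutions, whose jump rule is different from \eqref{eq:min}.

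The stochastic Stefan problem without surface tension is monotone, and was solved by {\sc Barbu \& Da Prato} \cite{BDP}. With surface tension, {\sc Yip} \cite{Yip} proved existence for a model driven by spatially correlated noise. We know of no global uniqueness result for general geometries, with or without noise. For motion by mean curvature, selection by noise was shown in particular configurations by {\sc Dirr, Luckhaus, \& Novaga} \cite{DLN} and {\sc Souganidis \& Yip} \cite{SY}. Their arguments use a comparison principle, which is not available here.

The general results on pathwise uniqueness by noise in Hilbert spaces do not apply either. The theorem of {\sc Da Prato, Flandoli, Priola, \& R\"ockner} \cite{DFPR} admits measurable drifts, provided they take values in the range of the noise operator. The works \cite{DF,AB,ABGS,Holder} concern H\"older-continuous drifts. In \eqref{eq:heat} the drift $-\Delta\chi$ is a discontinuous function of $e$, and it lies in the range of the noise operator only if $\chi\in H^{1+r}$, that is, only if there is no interface. The closest result is that of {\sc Bertacco, Orrieri, \& Scarpa} \cite{BOS}, who treat bounded measurable singular drifts in the same scaling range as ours and obtain uniqueness \emph{in law}.

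Our main results are the existence of a strong solution to \eqref{eq:0} (Theorem~\ref{th:1}) and its \emph{pathwise} uniqueness, together with a Lipschitz estimate in probability with respect to the initial datum (Theorem~\ref{th:2}). They apply to \eqref{eq:heat}--\eqref{eq:min} for all $\gamma,\eps>0$, all $r\in(0,1/2)$, and all $e_0\in L^2(\Td^2)$ (Theorem~\ref{th:3}).

The difference of two solutions formally solves a linear equation, whose coefficient is the Hessian of $\psi^*$ averaged along the segment between them. In finite dimensions such a linearization is a familiar route to uniqueness, see for instance \cite{CJ}: one shows that the norm of the coefficient is integrable in time and applies the Gronwall lemma. We have no such bound here. We use instead that the Hessian is nonnegative, and we do so three times. First, the expected second derivative in a fixed direction is estimated by a Gaussian integration by parts, and positivity lets us keep this estimate in the presence of the singular drift. Secondly, a concentration argument turns these directional estimates into a bound for the \emph{operator norm of the time integral} of the Hessian on each frequency band. Thirdly, the Cauchy-Schwarz inequality controls the interaction between bands, so that the linear equation can be solved path by path in a space of fractional regularity in time.

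Several tools are borrowed. The first step combines the removal of the drift near the final time, as in {\sc Debussche \& Romito} \cite{DR}, with the Gaussian Harnack inequality, see {\sc R\"ockner \& Wang} \cite{RW}. The second uses the dyadic martingale decomposition behind the stochastic sewing lemma of {\sc L\^e} \cite{Le}, and the matrix Azuma inequality of {\sc Tropp} \cite{Tropp}.

Let us also state the limits of the result. Our noise is rough in space, so that $u$ is a distribution and has no trace on the interface. The Gibbs-Thomson law is therefore imposed through \eqref{eq:min}, a condition which for continuous $u$ would not by itself imply the pointwise law. The link with the latter is that our solution is the limit of the implicit time discretization, whose temperatures are continuous and satisfy the Gibbs-Thomson law exactly. We do not study the limit $\eps\to0$, and the method does not reach three space dimensions, see Remark~\ref{rem:3d}.

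The assumptions and the abstract theorems are given in Section~\ref{sec:main}, and some preliminary material in Section~\ref{sec:prelim}. Section~\ref{sec:stab} contains the stability estimate on which everything depends. Existence and uniqueness are deduced from it in Sections~\ref{sec:exist} and~\ref{sec:uniq}. In Section~\ref{sec:appl} we return to the Stefan problem, give an example of nonuniqueness for $\eps=0$, and discuss further applications.

\section{Setting and main results}\label{sec:main}

Let $(\Omega,\cF,(\cF_t)_{t\ge0},\P)$ be a filtered probability space satisfying the usual conditions, and write $\E_t:=\E[\,\cdot\,|\cF_t]$. We fix a final time $T\in\N$. Let $H$ be a real separable Hilbert space with scalar product $(\cdot,\cdot)$, norm $\norm{\cdot}$, and orthonormal basis $(w_k)_{k\ge1}$. The symbol $\norm{\cdot}$ is also used for the operator norm. Let $W=\sum_k\beta_kw_k$ be an $(\cF_t)$-cylindrical Wiener process on $H$. We make the following assumptions.

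\begin{description}
\item[(H1)] $A$ is the self-adjoint operator on $H$ with $Aw_k=a_kw_k$, where $0\le a_1\le a_2\le\dots$ and, for some $C_A,d>0$,
\[
\#\{k:\ 1+a_k\le N^2\}\le C_AN^d\qquad\forall\,N\ge1.
\]
We set $S(t):=\exp(-tA)$ and $\Lambda:=(I+A)^{1/2}$. For $s\in\R$ we denote by $H^s$ the Hilbert scale with norms $\norm{x}_s:=\norm{\Lambda^sx}$.

\item[(H2)] $X$ is a separable Banach space with $H^{-\vartheta}\embed X\embed H^{-s_0}$ densely and continuously, for some $\vartheta\in(0,1]$ and $s_0\ge\vartheta$. We identify $X^*$ with a subspace of $H$, so that the duality $\ip{\cdot}{\cdot}$ between $X$ and $X^*$ extends $(\cdot,\cdot)$.

\item[(H3)] $G=\eps\Lambda^{1-r}$ with $\eps>0$ and $r\in(0,1)$. For some $r'\in(0,r)$ the series $\sum_k\beta_k(1)\Lambda^{-r'}w_k$ converges in $L^2(\Omega;X)$.

\item[(H4)] $\psi:H\to[0,+\infty]$ is proper and lower semicontinuous. Its domain $D(\psi)$ is bounded in $H$ and contained in $X^*$, and for every $\eta>0$ there is $C_\eta$ such that
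\[
\norm{\chi}_{X^*}\le\eta\,\psi(\chi)+C_\eta\qquad\forall\,\chi\in D(\psi).
\]

\item[(H5)] The sublevels of $\psi$ are bounded in $H^\sigma$ for some $\sigma\in(r,1]$. We set $\delta:=\sigma-r$.
\end{description}

For $y\in X$ we let $\cM(y)$ be the set of minimizers of $\psi-\ip{y}{\cdot}$ on $D(\psi)$.

\begin{remark}[Hypotheses (H2)--(H4)]\rm
These ensure that the problem makes sense: the stochastic convolution lives in $X$, and $\cM(y)$ is nonempty for all $y\in X$. They ask the noise not to be too rough.
\end{remark}

\begin{remark}[Hypothesis (H5)]\rm
This asks the noise to be rough enough. At a fixed time the stochastic convolution has Cameron-Martin space $H^r$, and (H5) places $\chi$ in a slightly smaller space. Removing the drift $A\chi$ by Girsanov's theorem would require $\chi\in H^{1+r}$.
\end{remark}

\begin{defin}[Solution]\label{def:sol}
Let $e_0\in H$. A \emph{solution} to \eqref{eq:0} is a pair $(e,\chi)$ of progressively measurable processes with values in $X$ and $H$, such that $e$ has continuous paths, $\chi\in\cM(e)$ a.e.~in $\Omega\times(0,T)$, and, $\P$-almost surely,
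\[
\ip{e(t)}{w_k}+a_k\int_0^t\ip{e(s)-\chi(s)}{w_k}\,ds=(e_0,w_k)+\eps(1+a_k)^{(1-r)/2}\beta_k(t)
\]
for all $k$ and $t\in[0,T]$. It is \emph{strong} if it is adapted to the augmented filtration of $W$.
\end{defin}

We approximate \eqref{eq:0} by an implicit scheme of the type used in \cite{Luckhaus}. Let $\tau>0$ with $T/\tau\in\N$, $t_i:=i\tau$, and $J:=(I+\tau A)^{-1}$. Pick $\chi_0\in\cM(e_0)$. For $i\ge1$ set $y_i:=J\big(e_{i-1}+G(W(t_i)-W(t_{i-1}))\big)$ and
\begin{equation}\label{eq:scheme}
\chi_i\in\operatorname*{argmin}_{\chi\in D(\psi)}\Big(\psi(\chi)-\tfrac12((I-J)\chi,\chi)-\ip{y_i}{\chi}\Big),\qquad e_i:=y_i+(I-J)\chi_i,
\end{equation}
where $\chi_i$ is chosen as a Borel function of $y_i$. In particular,
\[
e_i-e_{i-1}+\tau A(e_i-\chi_i)=G(W(t_i)-W(t_{i-1})).
\]
We put $(e^\tau,\chi^\tau)(t):=(e_i,\chi_i)$ for $t\in[t_i,t_{i+1})$.

\begin{thm}[Existence of strong solutions]\label{th:1}
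Assume {\em(H1)--(H5)} and let $e_0\in H$. The scheme \eqref{eq:scheme} is well defined. As $\tau\searrow0$, for any choice of the minimizers, $(e^\tau,\chi^\tau)$ converges in $L^2(\Omega\times(0,T);X\times H)$ to a strong solution of \eqref{eq:0}.
\end{thm}

\begin{thm}[Pathwise uniqueness and continuous dependence]\label{th:2}
Assume {\em(H1)--(H5)}. For all $R,\eta>0$ there is $C_{R,\eta}$ such that any two solutions $(e^1,\chi^1)$ and $(e^2,\chi^2)$, driven by the same $W$ and with $\norm{e_0^1},\norm{e_0^2}\le R$, satisfy
\begin{equation}\label{eq:dep}
\P\Big(\norm{e^1-e^2}_{L^2(0,T;H)}\le C_{R,\eta}\norm{e_0^1-e_0^2}_{-1}\Big)\ge1-\eta.
\end{equation}
For every solution and every $t\in(0,T]$, the set $\cM(e(t))$ is almost surely a singleton. In particular, if $e_0^1=e_0^2$, then $e^1$ and $e^2$ are indistinguishable and $\chi^1=\chi^2$ a.e.~in $\Omega\times(0,T)$.
\end{thm}

\section{Preliminary results}\label{sec:prelim}

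Assumptions (H1)--(H5) are in force until the end of Section~\ref{sec:uniq}. The letter $C$ denotes constants depending only on the data in these assumptions, on $T$, and on the radius $\rho$ fixed below.

\begin{lem}[Gaussian series]\label{lem:gauss}
Let $(x_k)_k$ be independent centered Gaussian variables with $\E x_k^2\le c^2(1+a_k)^{-r'}$. Then $\sum_kx_kw_k$ converges in $L^p(\Omega;X)$ for all $p<\infty$, with norm at most $C_pc$. If a sequence of such series has a common constant $c$ and each of its coordinates tends to $0$ in $L^2(\Omega)$, then it tends to $0$ in $L^2(\Omega;X)$.
\end{lem}
\begin{proof}
By the contraction principle and the equivalence of Gaussian moments \cite[Chs.~3--4]{LT}, the $L^p(\Omega;X)$-norm of any finite block of the series is at most $C_pc$ times the $L^2(\Omega;X)$-norm of the same block of the series in (H3). Both assertions follow.
\end{proof}

Let $Z(t):=\int_0^tS(t-s)G\,dW(s)$. Its coordinates are independent, with variances
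\begin{equation}\label{eq:q}
q_k(t)=\eps^2(1+a_k)^{1-r}\int_0^t\exp(-2a_ks)\,ds\ \ge\ \eps^2(1+a_k)^{1-r}\frac{t}{1+2a_kt}.
\end{equation}
The $k$-th coordinate of $Z(t)-Z(s)$ has variance at most
\[
\eps^2(1+a_k)^{1-r}\min\{|t-s|,a_k^{-1}\}\le C|t-s|^{r-r'}(1+a_k)^{-r'}.
\]
By Lemma~\ref{lem:gauss} and Kolmogorov's criterion, $Z$ has continuous paths in $X$. We also define
\[
\cT b(t):=\int_0^tAS(t-s)b(s)\,ds.
\]
Since $\norm{\Lambda^{-\mu}AS(t)}\le t^{\mu/2-1}$ for $\mu\in(0,1]$, the operator $\cT$ maps $L^\infty(0,T;H^s)$ boundedly into $C^0([0,T];H^{s-\mu})$, and
\begin{equation}\label{eq:T}
\norm{\cT b(t)}_X\le C\int_0^t(t-s)^{\vartheta/2-1}\norm{b(s)}\,ds.
\end{equation}
By solving for each coordinate, we see that the equation in Definition~\ref{def:sol} is equivalent to
\begin{equation}\label{eq:mild}
e=S(\cdot)e_0+\cT\chi+Z.
\end{equation}
As $D(\psi)$ is bounded in $H$, there is $C_0$, independent of $\rho$, such that
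\begin{equation}\label{eq:apriori}
\sup_{t\le T}\norm{S(t)e_0+\cT b(t)}_X\le C_0(1+\norm{e_0})\qquad\text{if $b$ takes values in }D(\psi)\cup\{0\}.
\end{equation}

We now localize the conjugate of $\psi$.

\begin{lem}[Properties of the minimizers]\label{lem:min}
Let $\rho>0$. There is a sublevel $K$ of $\psi$ such that the function
\[
\Psi(y):=\max_{\chi\in K}\big(\ip{y}{\chi}-\psi(\chi)\big),\qquad y\in X,
\]
and the set $\cM_\rho(y)$ of the corresponding maximizers have the following properties.
\begin{description}
\item[(M1)] $\cM_\rho(y)\ne\emptyset$ for all $y\in X$, and $\cM_\rho(y)=\cM(y)$ if $\norm{y}_X\le\rho$.
\item[(M2)] $K$ is compact in $H$, the graph of $\cM_\rho$ is closed in $X\times K$, and $\cM_\rho$ has a Borel selection $F:X\to K$. The function $\Psi$ is convex and Lipschitz-continuous, and $\cM_\rho\subset\partial\Psi$.
\item[(M3)] The set $\cN$ of points where $\cM_\rho$ is not a singleton is Borel, $F$ is continuous at each point of $X\setminus\cN$, and $\P(y+Z(t)\in\cN)=0$ for all $y\in X$ and $t>0$.
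\end{description}
\end{lem}
\begin{proof}
For $\norm{y}_X\le\rho$, (H4) gives $\psi-\ip{y}{\cdot}\ge\frac12\psi-C$, while the infimum of this function is at most $C$. Hence all minimizing sequences eventually lie in a sublevel $K$ which depends only on $\rho$. By (H4)--(H5), $K$ is compact in $H$ and bounded in $X^*$. As $H$ is dense in $X$, the duality is continuous on $X\times K$. Together with the lower semicontinuity of $\psi$ this gives (M1) and the closedness of the graph. A map with closed graph and nonempty values in a compact metric space has a Borel selection, by the Kuratowski--Ryll-Nardzewski theorem. The rest of (M2) holds since $\Psi$ is a maximum of uniformly Lipschitz affine functions.

By compactness and closedness of the graph, $F$ is continuous at points outside $\cN$. For the same reason, the set $\cN_k$ of those $y$ for which two elements of $\cM_\rho(y)$ have different $k$-th coordinates is a countable union of closed sets. If $y+sw_k\in\cN_k$, the convex function $\Psi(y+\,\cdot\,w_k)$ is not differentiable at $s$. Thus $\cN_k$ meets each line parallel to $w_k$ in a countable set. The $k$-th coordinate of $Z(t)$ has a density and is independent of the others, so $\P(y+Z(t)\in\cN_k)=0$. Finally, $\cN=\bigcup_k\cN_k$.
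\end{proof}

In the rest of this section and in the next one, $\rho$, $K$, $\Psi$, and $F$ are fixed, and
\[
B:=\sup_{\chi\in K}\norm{\chi}_\sigma<\infty.
\]
Let $\Pi_n$ be the orthogonal projection onto $H_n:=\operatorname{span}\{w_1,\dots,w_n\}$. For $j\ge0$, let $P_j$ be the orthogonal projection onto the span of those $w_k$ with $4^j\le1+a_k<4^{j+1}$. Let $\zeta_n$ be a centered Gaussian vector in $H_n$ with covariance $n^{-2}I$, and set
\[
\Psi_n(y):=\E\Psi(y+\zeta_n),\qquad y\in X.
\]
The function $z\mapsto\Psi_n(y+z)$ is smooth and convex on $H_n$. We denote its gradient and its Hessian at $z=0$ by $F_n(y)$ and $D_n(y)$.

\begin{lem}[Properties of $\Psi_n$]\label{lem:reg}
The following properties hold, with $C$ independent of $n$.
\begin{description}
\item[(P1)] $F_n$ and $D_n$ are bounded and continuous on $X$, $D_n\ge0$, and $\norm{F_n}_\sigma\le B$.
\item[(P2)] If $y_n\to y$ in $X$ and $y\notin\cN$, then $F_n(y_n)\to F(y)$ in $H$.
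\item[(P3)] For all $y\in X$, $j\ge0$, $\varphi\in P_jH_n$, and $0<h\le4^{-j}$,
\[
\E\big(D_n(y+Z(h))\varphi,\varphi\big)\le C\,2^{-j(1+\delta)}h^{-1/2}\norm{\varphi}^2.
\]
\end{description}
\end{lem}
\begin{proof}
Ad (P1). The entries of $F_n(y)$ and $D_n(y)$ are integrals of $x\mapsto\Psi(y+x)-\Psi(y)$ against derivatives of the density of $\zeta_n$. They are bounded and continuous because $\Psi$ is Lipschitz. The vector $\Pi_nF(y+x)$ is a subgradient of $x\in H_n\mapsto\Psi(y+x)$, hence its gradient for almost every $x$. Therefore
\begin{equation}\label{eq:Fn}
F_n(y)=\Pi_n\E F(y+\zeta_n),
\end{equation}
which gives $\norm{F_n}_\sigma\le B$.

Ad (P2). This follows from \eqref{eq:Fn}, since $\E\norm{\zeta_n}^2=1/n$ and $F$ is bounded and continuous at $y$.

Ad (P3). Write $\varphi_k$ and $Z_k$ for the coordinates. A Gaussian integration by parts in the first $n$ coordinates yields
\[
\E\big(D_n(y+Z(h))\varphi,\varphi\big)=\E\Big[\big(F_n(y+Z(h)),\varphi\big)\sum_{k\le n}\frac{\varphi_kZ_k(h)}{q_k(h)}\Big]
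\le B\norm{\varphi}_{-\sigma}\Big(\sum_{k\le n}\frac{\varphi_k^2}{q_k(h)}\Big)^{1/2}.
\]
We have $\norm{\varphi}_{-\sigma}\le2^{-j\sigma}\norm{\varphi}$. By \eqref{eq:q}, $q_k(h)^{-1/2}\le3\eps^{-1}2^{-j(1-r)}h^{-1/2}$ whenever $\varphi_k\neq0$.
\end{proof}

\section{A stability estimate}\label{sec:stab}

We say that $Y$ is a \emph{process with datum $y_0$ and drift $b$} if
\[
Y=S(\cdot)y_0+\cT b+Z,
\]
where $y_0\in H$ and $b$ is progressively measurable and bounded in $H^\sigma$. Such a process is continuous in $X$, and the difference of two of them is continuous in $H$. No relation between $b$ and $Y$ is assumed. The aim of this section is to estimate the distance between two such processes by their residuals $b-F(Y)$.

\begin{prop}[Stability]\label{prop:stab}
For $i=1,2$, let $Y^i$ be a process with datum $y_0^i$ and drift $b^i$, where $\norm{b^i}_\sigma\le B$. There is a random variable $L\ge0$ with $\E L\le C$ such that, $\P$-almost surely,
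\[
\norm{Y^1-Y^2}_{L^2(0,T;H)}\le\exp(L)\Big(\norm{y_0^1-y_0^2}_{-1}+\sum_{i=1}^2\norm{b^i-F(Y^i)}_{L^2(0,T;H)}\Big).
\]
The constant $C$ does not depend on $y_0^i$ and $b^i$.
\end{prop}

We need three lemmas. The first shows that bounds on Gaussian averages of a nonnegative function survive the addition of a drift.

\begin{lem}[Averages of nonnegative functions]\label{lem:avg}
There are $C>0$ and $\kappa\in(0,1)$ with the following property. Let $Y$ be a process with datum $y_0$ and drift $b$, where $\norm{b}_\sigma\le2B$. Let $0\le s<t\le T$ and $m>0$, and let $f:X\to[0,\infty)$ be lower semicontinuous with
\begin{equation}\label{eq:hypf}
\E f(y+Z(h))\le m\Big(\frac{t-s}{h}\Big)^{1/2}\qquad\forall\,y\in X,\quad\forall\,h\in(0,t-s].
\end{equation}
Then $\E_sf(Y(t))\le Cm$. Moreover, for every Borel set $U\subset X$,
\begin{equation}\label{eq:ac}
\P(Y(t)\in U)\le C\,\P\big(S(t)y_0+Z(t)\in U\big)^\kappa.
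\end{equation}
\end{lem}
\begin{proof}
For $l\ge0$ set $h_l:=2^{-l}(t-s)$ and $s_l:=t-h_l$. We remove the drift after time $s_l$ by letting
\[
Y_l:=Y(t)-\int_{s_l}^tAS(t-v)b(v)\,dv,\qquad x_l:=m^{-1}\E_sf(Y_l).
\]
The variable $Y_0$ is the sum of an $\cF_s$-measurable variable and of $\int_s^tS(t-v)G\,dW(v)$. The latter is independent of $\cF_s$ and distributed as $Z(t-s)$. Hence $x_0\le1$.

Fix $l$ and abbreviate $h:=h_{l+2}$. We can write
\[
Y_l=V+Z'+Z'',\qquad Y_{l+1}=V+\phi+Z'+Z'',
\]
where
\begin{gather*}
Z':=\int_{s_{l+1}}^{s_{l+2}}S(t-v)G\,dW(v),\qquad Z'':=\int_{s_{l+2}}^tS(t-v)G\,dW(v),\\
\phi:=\int_{2h}^{4h}AS(v)b(t-v)\,dv,
\end{gather*}
and both $V$ and $\phi$ are $\cF_{s_{l+1}}$-measurable. The coordinates of $Z'$ have variances $\exp(-2a_kh)q_k(h)$. By \eqref{eq:q}, the Cameron-Martin norm $|\phi|$ of $\phi$ with respect to $Z'$ satisfies
\begin{align*}
|\phi|&\le4Bh\,\sup_k\frac{a_k\exp(-a_kh)}{(1+a_k)^{\sigma/2}q_k(h)^{1/2}}\\
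&\le Ch^{1/2}\sup_{a\ge0}a^{(1-\delta)/2}(1+2ah)^{1/2}\exp(-ah)\le Ch^{\delta/2}\le C2^{-l\delta/2}.
\end{align*}
Let $g(y):=\E f(y+Z'')$, so that $0\le g\le2^{(l+2)/2}m$ by \eqref{eq:hypf}. For $p>1$, the Cameron-Martin formula and the H\"older inequality give
\[
\E_{s_{l+1}}g(V+\phi+Z')\le\big(\E_{s_{l+1}}g(V+Z')^p\big)^{1/p}\exp\Big(\frac{|\phi|^2}{2(p-1)}\Big).
\]
We choose $p=p_l:=1+2^{-l\delta/2}$, estimate $g^p\le(\sup g)^{p-1}g$, apply $\E_s$, and use Jensen's inequality. This yields
\[
x_{l+1}\le c_l\,x_l^{1/p_l},\qquad c_l:=\exp\big(C(l+1)2^{-l\delta/2}\big).
\]
Both $\prod_lc_l$ and $1/\kappa:=\prod_lp_l$ are finite. As $x_0\le1$, we obtain $x_l\le Cx_0^\kappa$ for all $l$. Since $Y_l\to Y(t)$ in $X$, Fatou's lemma gives
\[
\E_sf(Y(t))\le Cm\,x_0^\kappa\le Cm.
\]
For open $U$ we may take $f=1_U$, $s=0$, and $m=1$, which proves \eqref{eq:ac}. The case of Borel sets follows from the outer regularity of the Gaussian law.
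\end{proof}

The second lemma passes from conditional means to operator norms. What matters is that the power of the dimension $N$ does not depend on $p$. We use the matrix Azuma inequality \cite[Thm.~7.1]{Tropp}: if $(d_i)_i$ is a finite martingale difference sequence of symmetric $N\times N$ matrices with $\norm{d_i}\le c_i$ for constants $c_i$, then
\begin{equation}\label{eq:azuma}
\P\Big(\Big\|\sum_id_i\Big\|\ge x\Big)\le2N\exp\Big(-\frac{x^2}{8\sum_ic_i^2}\Big)\qquad\forall\,x>0.
\end{equation}

\begin{lem}[Integrals of nonnegative matrices]\label{lem:matrix}
Let $M$ be a bounded, continuous, adapted process on a compact interval $Q$, with values in the nonnegative symmetric $N\times N$ matrices. Assume that, for some $m>0$,
\[
\Big\|\E_s\int_s^tM(v)\,dv\Big\|\le m\Big(\frac{t-s}{|Q|}\Big)^{1/2}\qquad\forall\,[s,t]\subset Q.
\]
Then $\E\norm{\int_QM}^p\le C_pN^2m^p$ for all $p\ge1$, where $C_p$ depends only on $p$.
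\end{lem}
\begin{proof}
For an interval $E\subset Q$ set $\mu(E):=\int_EM$ and $\bar\mu(E):=\E_{\inf E}\,\mu(E)$. Let $\mathcal D_l$ be the partition of $Q$ into $2^l$ equal intervals, and $\Sigma_l:=\sum_{E\in\mathcal D_l}\bar\mu(E)$. Then $\norm{\Sigma_0}\le m$. Denoting by $E^+$ the right half of $E$, we have
\[
\Sigma_{l+1}-\Sigma_l=\sum_{E\in\mathcal D_l}\big(\bar\mu(E^+)-\E_{\inf E}\,\bar\mu(E^+)\big).
\]
This is a sum of $2^l$ martingale differences. Each has norm at most $2^{-l/2}m$, being the difference of two nonnegative matrices with that bound. By \eqref{eq:azuma}, for every $\ell\in\N$,
\[
\P\big(\norm{\Sigma_{l+1}-\Sigma_l}\ge\ell^{1/2}m\big)\le2N\exp(-\ell/8).
\]
The remainder $\mu(Q)-\Sigma_\ell=\sum_{E\in\mathcal D_\ell}(\mu(E)-\bar\mu(E))$ is also a sum of martingale differences. They are orthogonal for the Hilbert-Schmidt product, and the Hilbert-Schmidt norm of a nonnegative matrix is at most its trace. Hence
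\begin{align*}
\E\norm{\mu(Q)-\Sigma_\ell}^2&\le\sum_{E\in\mathcal D_\ell}\E(\Tr\mu(E))^2
=2\sum_{E\in\mathcal D_\ell}\E\int_E\Tr M(s)\;\E_s\!\int_s^{\sup E}\Tr M(v)\,dv\,ds\\
&\le2Nm\,2^{-\ell/2}\,\E\Tr\mu(Q)\le2N^2m^22^{-\ell/2}.
\end{align*}
Summing over the levels $l<\ell$ and using Chebyshev's inequality for the remainder, we get
\[
\P\big(\norm{\mu(Q)}>(2+\ell^{3/2})m\big)\le2N\ell\exp(-\ell/8)+2N^22^{-\ell/2}\qquad\forall\,\ell\in\N.
\]
The moment bounds follow.
\end{proof}

The third lemma is deterministic. Let $M$ be a continuous function on $[0,T]$ with values in the nonnegative symmetric operators on $H_n$. We define
\begin{equation}\label{eq:Xi}
\Xi(M):=\sup_{j,l\ge0}\ \sup_Q\ 2^{j(2+\delta/2)}\,2^{l/3}\,\Big\|\int_QP_jM(t)P_j\,dt\Big\|,
\end{equation}
where $Q$ runs through the dyadic subintervals of $[0,T]$ of length $4^{-j}2^{-l}$.

\begin{lem}[The linearized equation]\label{lem:lin}
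Let $M$ be as above, with $\Xi:=\Xi(M)<\infty$. If $g\in L^2(0,T;H_n)$ and $z\in H^1(0,T;H_n)$ satisfy $z'+Az=A(Mz+g)$, then
\[
\norm{z}_{L^2(0,T;H)}\le\exp\big(C(1+\Xi)^{8/\delta}\big)\big(\norm{z(0)}_{-1}+\norm{g}_{L^2(0,T;H)}\big),
\]
where $C$ depends only on $\delta$ and $T$.
\end{lem}
\begin{proof}
Extend $M$ and $g$ by zero to $\R$. For $f\in L^2(\R;H_n)$ let $\hat f_k(\xi):=\int_\R\exp(-\mathrm i\xi t)(f(t),w_k)\,dt$, and set
\[
[f]^2:=\int_\R(Mf,f)\,dt,\qquad\norm{f}_*^2:=\sum_{k\le n}\int_\R\omega_k(\xi)|\hat f_k(\xi)|^2\,\frac{d\xi}{2\pi},
\]
with the weights
\[
\omega_k(\xi):=(1+a_k)^{-\delta/8}\Big(1+\frac{|\xi|}{1+a_k}\Big)^{4/5}.
\]
As $M$ is nonnegative and bounded, $[\,\cdot\,]$ is a continuous seminorm on $L^2(\R;H_n)$. We claim that
\begin{equation}\label{eq:form}
[f]^2\le C_1\Xi\,\norm{f}_*^2,\qquad C_1=C_1(\delta).
\end{equation}
Fix $j$, and let $f^l$ be the function obtained by averaging $P_jf$ on the dyadic intervals of length $h_l:=4^{-j}2^{-l}$. If $\varphi$ takes values in $P_jH_n$ and is constant on each of these intervals, then \eqref{eq:Xi} gives
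\[
[\varphi]^2\le\Xi\,2^{-j\delta/2}\,2^{2l/3}\norm{\varphi}_{L^2(\R;H)}^2.
\]
By Plancherel's theorem and the inequality $|\exp(\mathrm ix)-1|\le2|x|^{2/5}$,
\[
\norm{P_jf-f^l}_{L^2(\R;H)}^2\le2\sup_{|s|\le h_l}\norm{P_jf(\cdot+s)-P_jf}_{L^2(\R;H)}^2\le C\,2^{-4l/5}\,2^{j\delta/4}\norm{P_jf}_*^2.
\]
We also have $\norm{f^0}_{L^2(\R;H)}^2\le C2^{j\delta/4}\norm{P_jf}_*^2$. Expanding $P_jf=f^0+\sum_{l\ge1}(f^l-f^{l-1})$, we find
\[
[P_jf]\le C\,\Xi^{1/2}\,2^{-j\delta/8}\norm{P_jf}_*\sum_{l\ge0}2^{l/3-2l/5}.
\]
The last series converges, and summation over $j$ proves \eqref{eq:form}.

Let now $\lambda\ge1$. Continue $z$ to $(T,\infty)$ as a solution of the equation, and set $v(t):=\exp(-\lambda t)z(t)$ for $t\ge0$ and $v(t):=0$ for $t<0$. With $\varphi:=Mv$ and $g^\lambda(t):=\exp(-\lambda t)g(t)$, the equation reads
\begin{equation}\label{eq:fourier}
\hat v_k=\frac{(z(0),w_k)}{\mathrm i\xi+\lambda+a_k}+m_k\,\widehat{g^\lambda}_k+m_k\,\hat\varphi_k,\qquad m_k(\xi):=\frac{a_k}{\mathrm i\xi+\lambda+a_k}.
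\end{equation}
We have $|m_k|\le1$ and $|m_k|\le\sqrt2\,\big(1+\frac{|\xi|+\lambda-1}{1+a_k}\big)^{-1}$. Since $\delta/8\le1/5$, it follows that
\begin{equation}\label{eq:mult}
\omega_k|m_k|^2\le\omega_k|m_k|\le\sqrt2\,(1+a_k)^{-\delta/8}\Big(\frac{\lambda+a_k}{1+a_k}\Big)^{-1/5}\le\sqrt2\,\lambda^{-\delta/8}.
\end{equation}
Moreover, $\int_\R(1+\omega_k)|\mathrm i\xi+\lambda+a_k|^{-2}\,d\xi\le C(1+a_k)^{-1}$. Hence the first two terms in \eqref{eq:fourier} are bounded, both in $\norm{\cdot}_*$ and in $L^2(\R;H)$, by $C\Theta$, where
\[
\Theta:=\norm{z(0)}_{-1}+\norm{g}_{L^2(0,T;H)}.
\]
As $\varphi\in L^2(\R;H_n)$, we also see that $\norm{v}_*<\infty$.

By the Cauchy-Schwarz inequality and \eqref{eq:form}, $\int_\R(\varphi,f)\,dt\le[v][f]\le C_1\Xi\norm{v}_*\norm{f}_*$. The choice $\hat f_k=\hat\varphi_k/\omega_k$ gives
\[
\Big(\sum_{k\le n}\int_\R\frac{|\hat\varphi_k|^2}{\omega_k}\,\frac{d\xi}{2\pi}\Big)^{1/2}\le C_1\Xi\norm{v}_*.
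\]
Using this and \eqref{eq:mult} for the last term in \eqref{eq:fourier}, we arrive at
\[
\norm{v}_*\le C\Theta+\sqrt2\,\lambda^{-\delta/8}C_1\Xi\norm{v}_*,\qquad\norm{v}_{L^2(\R;H)}\le C\Theta+C\,\Xi\norm{v}_*.
\]
For $\lambda:=(1+4C_1\Xi)^{8/\delta}$ the first inequality yields $\norm{v}_*\le C\Theta$. The second then gives $\norm{z}_{L^2(0,T;H)}\le C(1+\Xi)\exp(\lambda T)\,\Theta$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Set $z_n:=\Pi_n(Y^1-Y^2)$ and
\[
M_n(t):=\int_0^1D_n\big(Y^2(t)+\theta z_n(t)\big)\,d\theta.
\]
By (P1), $M_n$ is bounded, continuous, adapted, and nonnegative. Since $M_nz_n=F_n(Y^2+z_n)-F_n(Y^2)$, we have
\begin{equation}\label{eq:zn}
z_n'+Az_n=A(M_nz_n+g_n),\qquad g_n:=\Pi_n(b^1-b^2)-F_n(Y^2+z_n)+F_n(Y^2).
\end{equation}

For each $\theta\in[0,1]$, the process $Y^2+\theta z_n$ has drift $b^2+\theta\Pi_n(b^1-b^2)$, whose $H^\sigma$-norm is at most $2B$. Let $0<t-s\le4^{-j}$ and $\varphi\in P_jH_n$. By (P3), the nonnegative continuous function $f:=(D_n(\cdot)\varphi,\varphi)$ satisfies \eqref{eq:hypf} with $m=C2^{-j(1+\delta)}(t-s)^{-1/2}\norm{\varphi}^2$. We apply Lemma~\ref{lem:avg}, integrate in $\theta$, and let $\varphi$ vary in a countable dense set, obtaining
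\[
\norm{\E_sP_jM_n(t)P_j}\le C2^{-j(1+\delta)}(t-s)^{-1/2}.
\]
Consequently, Lemma~\ref{lem:matrix} applies to $P_jM_nP_j$ on each interval of length $4^{-j}2^{-l}$, with $m=C2^{-j(2+\delta)}2^{-l/2}$ and, by (H1), with $N\le C2^{jd}$. There are $T4^j2^l$ dyadic intervals of this length in $[0,T]$. Bounding the supremum in \eqref{eq:Xi} by a sum, we get
\[
\E\,\Xi(M_n)^p\le C(p)\sum_{j,l\ge0}4^j\,2^l\,4^{jd}\,2^{-jp\delta/2}\,2^{-lp/6}.
\]
We fix $p\ge8/\delta$ so large that the series converges. The bound is independent of $n$, so by Fatou's lemma $\Xi:=\liminf_n\Xi(M_n)$ satisfies $\E\,\Xi^p\le C$.

By \eqref{eq:ac} and (M3), $Y^1$ and $Y^2$ lie outside $\cN$ a.e.~in $\Omega\times(0,T)$. Since $Y^2+z_n\to Y^1$ pointwise in $X$, (P2) and dominated convergence show that, $\P$-almost surely,
\[
g_n\to\big(b^1-F(Y^1)\big)-\big(b^2-F(Y^2)\big)\qquad\text{in }L^2(0,T;H).
\]
For each such sample point we apply Lemma~\ref{lem:lin} to \eqref{eq:zn}, and let $n\to\infty$ along a subsequence realizing $\Xi$. The assertion follows with $L:=C(1+\Xi)^{8/\delta}$.
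\end{proof}

\section{Existence of strong solutions: Proof of Theorem \ref{th:1}}\label{sec:exist}

We check that the scheme is consistent (Subsection~\ref{s:1}) and that its residual vanishes (Subsection~\ref{s:2}). Proposition~\ref{prop:stab} then shows that it converges on the given probability space (Subsection~\ref{s:3}).

\subsection{The discrete problem}\label{s:1}
Iterating \eqref{eq:scheme} gives
\begin{equation}\label{eq:disc}
e_i=J^ie_0+v_i+Z_i^\tau,
\end{equation}
where
\[
v_i:=\sum_{l=1}^iJ^{i-l}(I-J)\chi_l,\qquad Z_i^\tau:=\sum_{l=1}^iJ^{i-l+1}G\big(W(t_l)-W(t_{l-1})\big).
\]
The coordinates of $Z_i^\tau$ are independent, with variances
\[
\eps^2(1+a_k)^{1-r}\,\tau\sum_{l=1}^i(1+\tau a_k)^{-2l}\le C(1+a_k)^{-r}.
\]
Thus $Z_i^\tau$ and $y_i$ take values in $X$, by Lemma~\ref{lem:gauss}. The quadratic term in \eqref{eq:scheme} is continuous on $H$ and bounded on $D(\psi)$. Hence the proof of Lemma~\ref{lem:min} provides a minimizer $\chi_i$ which is a Borel function of $y_i$. The scheme is therefore well defined, and $(e^\tau,\chi^\tau)$ is adapted to the augmented filtration of $W$. As $I-J\ge0$, minimality gives
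\[
\psi(\chi)-\psi(\chi_i)\ge\ip{y_i}{\chi-\chi_i}+\big((I-J)\chi_i,\chi-\chi_i\big)=\ip{e_i}{\chi-\chi_i}\qquad\forall\,\chi\in D(\psi),
\]
that is, $\chi^\tau\in\cM(e^\tau)$. We claim that, as $\tau\searrow0$,
\begin{equation}\label{eq:cons}
e^\tau-\big(S(\cdot)e_0+\cT\chi^\tau+Z\big)\to0\qquad\text{in }L^2(\Omega\times(0,T);X).
\end{equation}
Fix $t$ and let $i:=\lfloor t/\tau\rfloor$. Clearly $J^ie_0\to S(t)e_0$ in $H$. Each coordinate of $Z_i^\tau-Z(t)$ tends to $0$ in $L^2(\Omega)$, so $Z_i^\tau\to Z(t)$ in $L^2(\Omega;X)$ by Lemma~\ref{lem:gauss}. Next, for $l\ge1$,
\[
\norm{\Lambda^{-\vartheta/2}J^{l-1}(I-J)}\le\sup_{a\ge0}\frac{\tau a^{1-\vartheta/4}}{1+l\tau a}\le\tau(l\tau)^{\vartheta/4-1}.
\]
Therefore $v_i$, like $\cT\chi^\tau(t)$, is bounded in $H^{-\vartheta/2}$ by a deterministic constant. The $k$-th coordinate of $v_i-\cT\chi^\tau(t)$ is
\[
\sum_{l=1}^i\frac{\tau a_k(\chi_l,w_k)}{(1+\tau a_k)^{i-l+1}}-\int_0^ta_k\exp(-a_k(t-s))\,(\chi^\tau(s),w_k)\,ds.
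\]
For fixed $k$ it is $O(\tau)$, uniformly on $\Omega$. Hence $v_i-\cT\chi^\tau(t)\to0$ in $H^{-\vartheta}$, uniformly on $\Omega$. All three differences are bounded in $L^2(\Omega;X)$ uniformly in $t$ and $\tau$, and \eqref{eq:cons} follows from \eqref{eq:disc} by dominated convergence.

\subsection{The residual}\label{s:2}
Fix $\rho>1$ and the corresponding objects of Lemma~\ref{lem:min}. Define
\begin{gather*}
b^\tau:=\chi^\tau1_{\{\norm{e^\tau}_X\le\rho\}},\qquad Y^\tau:=S(\cdot)e_0+\cT b^\tau+Z,\\
\Omega_\rho:=\Big\{C_0(1+\norm{e_0})+\sup_{t\le T}\norm{Z(t)}_X\le\rho-1\Big\}.
\end{gather*}
By (M1), $\norm{b^\tau}_\sigma\le B$. In the rest of this section, convergence in measure refers to $\Omega_\rho\times(0,T)$. On this set $\norm{Y^\tau}_X\le\rho-1$, by \eqref{eq:apriori}. By \eqref{eq:apriori} and \eqref{eq:cons}, the measure of its part where $\norm{e^\tau}_X>\rho$ tends to $0$. Taking \eqref{eq:T} into account, we infer that
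\begin{equation}\label{eq:meas}
\norm{b^\tau-\chi^\tau}\to0\quad\text{and}\quad\norm{e^\tau-Y^\tau}_X\to0\qquad\text{in measure}.
\end{equation}
We now show that, for any two sequences of time steps $\tau,\tau'\searrow0$,
\begin{equation}\label{eq:impl}
\norm{e^{\tau'}-Y^\tau}_X\to0\ \text{ in measure}\quad\Longrightarrow\quad\norm{\chi^{\tau'}-F(Y^\tau)}\to0\ \text{ in measure}.
\end{equation}
Fix $c>0$. For $\eta\in(0,1)$ let $U_\eta$ be the set of those $y\in X$ for which $\bigcup_{\norm{y'-y}_X<\eta}\cM_\rho(y')$ has diameter larger than $c$ in $H$. These sets are open and decrease as $\eta\searrow0$. By (M2), their intersection is contained in $\cN$. Hence \eqref{eq:ac} and (M3) give
\[
\sup_\tau\int_0^T\P(Y^\tau(t)\in U_\eta)\,dt\le C\int_0^T\P\big(S(t)e_0+Z(t)\in U_\eta\big)^\kappa\,dt\to0\qquad\text{as }\eta\searrow0.
\]
At points of $\Omega_\rho\times(0,T)$ where $\norm{e^{\tau'}-Y^\tau}_X<\eta$ we have $\chi^{\tau'}\in\cM_\rho(e^{\tau'})$. If in addition $Y^\tau\notin U_\eta$, then $\norm{\chi^{\tau'}-F(Y^\tau)}\le c$. This proves \eqref{eq:impl}.

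Taking $\tau'=\tau$ and using \eqref{eq:meas} and the boundedness of $D(\psi)$, we conclude that
\begin{equation}\label{eq:res}
\norm{b^\tau-F(Y^\tau)}_{L^2(0,T;H)}\to0\qquad\text{in probability on }\Omega_\rho.
\end{equation}

\subsection{Passage to the limit}\label{s:3}
Let $\tau,\tau'\searrow0$, and apply Proposition~\ref{prop:stab} to $Y^\tau$ and $Y^{\tau'}$. The variables $L$ depend on the pair, but they are bounded in $L^1(\Omega)$. Thus \eqref{eq:res} gives $\norm{Y^\tau-Y^{\tau'}}\to0$ in measure. By \eqref{eq:meas}, the hypothesis of \eqref{eq:impl} holds for both pairs $(\tau,\tau')$ and $(\tau,\tau)$. It follows that $\norm{\chi^\tau-\chi^{\tau'}}\to0$ in measure.

Since $\P(\Omega_\rho)\to1$ as $\rho\to\infty$ and $D(\psi)$ is bounded, $(\chi^\tau)_\tau$ is a Cauchy family in $L^2(\Omega\times(0,T);H)$. Its limit $\chi$ has a bounded version which is progressively measurable for the augmented filtration of $W$. Define $e$ by \eqref{eq:mild}. Then $e$ is continuous in $X$ and adapted to the same filtration, and $e^\tau\to e$ in $L^2(\Omega\times(0,T);X)$ by \eqref{eq:T} and \eqref{eq:cons}. The graph of $\cM$ is closed by (M1)--(M2), so that $\chi\in\cM(e)$ almost everywhere. Hence $(e,\chi)$ is a strong solution.

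\section{Uniqueness and continuous dependence: Proof of Theorem \ref{th:2}}\label{sec:uniq}

Given $R$ and $\eta$, choose $\rho$ so large that the event
\[
\Omega':=\Big\{C_0(1+R)+\sup_{t\le T}\norm{Z(t)}_X\le\rho\Big\}
\]
has probability at least $1-\eta/2$. For $i=1,2$, let $Y^i$ be the process with datum $e_0^i$ and drift $b^i:=\chi^i1_{\{\chi^i\in K\}}$. On $\Omega'$ we have $\sup_t\norm{e^i(t)}_X\le\rho$, by \eqref{eq:mild} and \eqref{eq:apriori}. By (M1), almost surely on $\Omega'$,
\[
Y^i=e^i\ \text{ on }[0,T],\qquad b^i=\chi^i\in\cM_\rho(Y^i)\ \text{ a.e.~in }(0,T).
\]
For each $t>0$ we have $\P(Y^i(t)\in\cN)=0$, by \eqref{eq:ac} and (M3). Hence $\cM(e^i(t))$ is almost surely a singleton on $\Omega'$. As $\eta$ is arbitrary, the same holds on $\Omega$.

It also follows that $b^i=F(Y^i)$ a.e.~in $\Omega'\times(0,T)$. Proposition~\ref{prop:stab} then reduces to
\[
\norm{e^1-e^2}_{L^2(0,T;H)}\le\exp(L)\,\norm{e_0^1-e_0^2}_{-1}\qquad\text{a.s.~on }\Omega',
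\]
with $\E L\le C$. By Markov's inequality, \eqref{eq:dep} holds with $C_{R,\eta}:=\exp(2C/\eta)$.

If $e_0^1=e_0^2$, we let $\eta\searrow0$ and use the continuity of the paths to see that $e^1$ and $e^2$ are indistinguishable. Since $\cM(e^1)$ is a singleton almost everywhere, $\chi^1=\chi^2$ almost everywhere as well.

\section{Applications}\label{sec:appl}

\subsection{The planar Stefan problem with surface tension}
Let $H=L^2(\Td^2)$ and $A=-\Delta$, and let $(w_k)_k$ be the real trigonometric basis. Then (H1) holds with $d=2$. Given $r\in(0,1/2)$, we choose
\[
\sigma\in\Big(r,\frac12\Big),\qquad p>\frac3{2r},\qquad\alpha:=1-\frac3{2p},\qquad X:=H^{-\alpha,p}(\Td^2),
\]
where $H^{s,p}$ is the Bessel potential space with norm $\norm{\Lambda^s\cdot}_{L^p}$. Its dual is $X^*=H^{\alpha,p'}(\Td^2)$. We define
\[
\psi(\chi):=\gamma\Per(\chi)+\tfrac12\norm{\chi}^2\quad\text{if }\chi\in BV(\Td^2;\{0,1\}),\qquad\psi(\chi):=+\infty\quad\text{otherwise}.
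\]
Expanding the square shows that $\chi\in\cM(e)$ is equivalent to \eqref{eq:min} with $u=e-\chi$. By a solution to \eqref{eq:heat}--\eqref{eq:min} we thus mean a pair $(u,\chi)$ such that $(u+\chi,\chi)$ satisfies Definition~\ref{def:sol}.

\begin{thm}[Well-posedness of the Stefan problem]\label{th:3}
Let $\gamma,\eps>0$, $r\in(0,1/2)$, and $e_0\in L^2(\Td^2)$. For every $T\in\N$, problem \eqref{eq:heat}--\eqref{eq:min} with initial enthalpy $e_0$ has a strong solution on $[0,T]$. Solutions are pathwise unique and satisfy the continuous dependence estimate \eqref{eq:dep}.

The solution is the limit of the scheme \eqref{eq:scheme} in the sense of Theorem~\ref{th:1}. Almost surely, for all $i\ge1$, the discrete temperature $u_i:=e_i-\chi_i$ is continuous on $\Td^2$ and satisfies the Gibbs-Thomson law
\begin{equation}\label{eq:GT}
\gamma\int_{\Td^2}\big(\operatorname{div}\phi-\nu_i\cdot\nabla\phi\,\nu_i\big)\,d|D\chi_i|=\int_{\Td^2}u_i\,\phi\cdot\nu_i\,d|D\chi_i|\qquad\forall\,\phi\in C^\infty(\Td^2;\R^2),
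\end{equation}
where $\nu_i$ is the outer normal to $\{\chi_i=1\}$.
\end{thm}
\begin{proof}
The Sobolev embedding $H^{1-2/p}\embed L^p$ gives (H2), with $\vartheta=1/(2p)$ and $s_0=\alpha$. The functions $w_k$ are uniformly bounded, so that
\begin{equation}\label{eq:Lq}
\E\Big\|\sum_kc_k\beta_k(1)w_k\Big\|_{L^q}^q\le C_q\Big(\sum_kc_k^2\Big)^{q/2}\qquad\forall\,q\in[2,\infty).
\end{equation}
For $r'\in(3/(2p),r)$ we have $\alpha+r'>1$, hence $\sum_k(1+a_k)^{-\alpha-r'}<\infty$. This proves (H3).

Let $\chi\in D(\psi)$ and $q\in(1,2]$. Since $|\chi-S(h)\chi|\le1$,
\[
\norm{\chi-S(h)\chi}_{L^q}^q\le\norm{\chi-S(h)\chi}_{L^1}\le Ch^{1/2}\Per(\chi).
\]
Inserting this in the formula $\Lambda^s=c_s\int_0^\infty\big(I-\exp(-h)S(h)\big)h^{-1-s/2}\,dh$, we obtain
\begin{equation}\label{eq:BV}
\norm{\Lambda^s\chi}_{L^q}\le C_{s,q}\big(1+\Per(\chi)\big)^{1/q}\qquad\text{for }0<s<1/q.
\end{equation}
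The choice $(s,q)=(\sigma,2)$ gives (H5). The choice $(s,q)=(\alpha,p')$ is allowed because $\alpha<1-1/p$, and it gives the inequality in (H4) because $1/p'<1$. The remaining parts of (H4) are clear. Theorems~\ref{th:1} and~\ref{th:2} therefore apply.

It remains to prove the assertions on $u_i$. We have
\[
u_i=J(e_{i-1}-\chi_i)+JG\big(W(t_i)-W(t_{i-1})\big).
\]
The first term lies in $H^{2-\alpha,p}\embed C^0(\Td^2)$. The coordinates of the second have variances at most $C_\tau(1+a_k)^{-1-r}$. By \eqref{eq:Lq} it lies in $H^{r/2,q}$ for all $q<\infty$, so it is continuous too. Up to an additive constant, the functional minimized in \eqref{eq:scheme} equals
\[
\chi\mapsto\gamma\Per(\chi)-\int_{\Td^2}u_i\chi\,dx+\tfrac12\big(J(\chi-\chi_i),\chi-\chi_i\big).
\]
Let $\chi^s$ be the image of $\chi_i$ under the flow of $\phi$ at time $s$. Then $\norm{\chi^s-\chi_i}_{L^1}=\norm{\chi^s-\chi_i}^2=O(|s|)$. As $J$ maps $L^2$ into $L^\infty$, the quadratic term is $O(|s|^{3/2})$ at $\chi^s$. The first variation formulas for the perimeter and for the integral of a continuous function \cite[Ch.~17]{Maggi} now give \eqref{eq:GT}.
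\end{proof}

\begin{remark}[Three space dimensions]\label{rem:3d}\rm
On $\Td^d$, and for $0<r\le1/2$, the integral of $Z(t)$ over a ball of small radius $\ell$ has standard deviation of order $\ell^{d/2+r}$, whereas the perimeter is of order $\ell^{d-1}$. For the perimeter to dominate one needs $r>d/2-1$. On the other hand, (H5) forces $r<1/2$. The two conditions are compatible for $d=2$ and just fail to be so for $d=3$, a case which we leave open.
\end{remark}

\subsection{Nonuniqueness without noise}
The assumption $\eps>0$ cannot be dropped, even if one imposes the Gibbs-Thomson law in addition to \eqref{eq:min} and prescribes both $u(0)$ and $\chi(0)$.

Let $\gamma\le1/8$ and let $E$ be the strip $\{0<x_1<4\gamma\}$. For any $t_*>0$ define
\[
(u,\chi)(t):=\begin{cases}(0,1_E)&\text{if }t\le t_*,\\ \big(S(t-t_*)1_E,\,0\big)&\text{if }t>t_*.\end{cases}
\]
The enthalpy $e(t)=S((t-t_*)^+)1_E$ is continuous in $L^2$, and \eqref{eq:heat} holds with $\eps=0$. The Gibbs-Thomson law holds because the interface is either flat and at zero temperature, or empty.

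To check \eqref{eq:min}, let $g=g(x_1)$ be the periodic piecewise affine function which increases from $-1$ to $1$ on $[0,4\gamma]$ and decreases back to $-1$ on $[4\gamma,1]$. Since $\gamma\le1/8$, we have $1_E-\frac12\le\gamma\,\partial_1g$. Hence, for all $s\ge0$ and $\tilde\chi\in D(\psi)$,
\[
\psi(\tilde\chi)-\big(S(s)1_E,\tilde\chi\big)\ge\gamma\Per(\tilde\chi)-\gamma\int_{\Td^2}\tilde\chi\,\partial_1S(s)g\,dx\ge0,
\]
because $|S(s)g|\le1$. The left-hand side vanishes for $\tilde\chi=0$, and also for $\tilde\chi=1_E$ when $s=0$. Thus $\chi(t)\in\cM(e(t))$ for all $t$. The strip may freeze at any time $t_*$, and we obtain a continuum of solutions with the same initial state.

\subsection{Crystalline and multiphase energies}
In checking (H4)--(H5) we used little about the perimeter. Let $\psi:L^2(\Td^2)\to[0,+\infty]$ be any proper, lower semicontinuous functional whose domain is bounded in $L^\infty$ and which satisfies $\psi(\chi)\ge c\,|D\chi|(\Td^2)$ for some $c>0$. Then \eqref{eq:BV} holds with the total variation in place of the perimeter, and Theorems~\ref{th:1} and~\ref{th:2} apply for all $r\in(0,1/2)$.

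This includes the anisotropic energies $\int a(\nu)\,d|D\chi|+\frac12\norm{\chi}^2$ on $BV(\Td^2;\{0,1\})$, where $a$ is an arbitrary norm on $\R^2$, crystalline ones among them. It also includes models with finitely many phases of distinct latent heats. There $\chi$ takes its values among the latent heats, and the interfacial energy is any lower semicontinuous one with positive surface tensions.

\subsection{Reaction-diffusion systems with discontinuous kinetics}
Let $d\le3$ and let $\Phi:\R^m\to\R$ be convex and Lipschitz-continuous, with $\Phi(0)=0$. Take $A=I-\Delta$ on $H=H^1(\Td^d;\R^m)$ and $X=L^2(\Td^d;\R^m)$. Then $X^*=H^2(\Td^d;\R^m)$ and $\ip{y}{\chi}=\int y\cdot A\chi\,dx$. Set $\psi(\chi):=\int\Phi^*(A\chi)\,dx$ on $X^*$ and $\psi:=+\infty$ elsewhere.

The domain of $\psi$ is bounded in $X^*$, so that (H4) and (H5) hold with $\sigma=1$. Assumptions (H1)--(H3) hold for $\max\{0,d/2-1\}<r<1$. Moreover, $\chi\in\cM(y)$ means that $A\chi\in\partial\Phi(y)$ almost everywhere. Theorems~\ref{th:1} and~\ref{th:2} thus give strong existence and pathwise uniqueness for the system
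\[
de+(I-\Delta)e\,dt\in\partial\Phi(e)\,dt+G\,dW,\qquad e(0)\in H^1(\Td^d;\R^m),
\]
whose noise has a covariance in $L^2$ comparable to $(I-\Delta)^{-r}$.

\begin{thebibliography}{99}
\bibitem{Luckhaus} S.~Luckhaus. Solutions for the two-phase Stefan problem with the Gibbs-Thomson law for the melting temperature. {\em European J. Appl. Math.}, 1:101--111, 1990.
\end{thebibliography}

\end{document}
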